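\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\gon}{\operatorname{gon}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\bb}{\mathbb}
\newcommand{\ovl}{\overline}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}
\title{Gonality of Modular Curves via the Gauss--Manin Connection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Abramovich \cite{Abr96} showed that the gonality of a complex modular curve is at least a constant times its index. Poonen \cite{Poo07} predicted that this remains true in characteristic $p$, with a constant independent of $p$. We prove Poonen's conjecture with the constant $1/96$. As a consequence, the constant $1/96$ is also valid over $\bb{C}$ for every congruence subgroup. This was previously known only under Selberg's eigenvalue conjecture.
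\end{abstract}

\maketitle

\section{Introduction}
In 1996, Abramovich \cite{Abr96} proved a linear lower bound for the gonality of complex modular curves. Here the gonality $\gon(X)$ of a curve over an algebraically closed field is the least degree of a non-constant map $X \to \bb{P}^1$. For a congruence subgroup $\Gamma \subseteq \PSL_2(\bb{Z})$ of index $D$, his bound is
$$\gon(X_\Gamma) \geq \lambda D/24,$$
where $\lambda$ is any lower bound for the non-zero spectrum of the Laplacian. The proof rests on an inequality of Li and Yau \cite{LY82}. The value $\lambda = 975/4096$ of Kim and Sarnak \cite{KS03} gives $D/100.83$, and Selberg's conjectural value $\lambda = 1/4$ would give $D/96$.
\par
Gonality can drop under specialization, so this says nothing in characteristic $p$. There the modular curves $X_G$ over $\ovl{\bb{F}}_p$ are indexed by the open subgroups $G$, containing $-1$, of
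$$S = \bb{Z}_p^{\times} \times \prod_{\ell \neq p} \SL_2(\bb{Z}_\ell),$$
where the first factor accounts for Igusa level structures. Poonen \cite[Section 1]{Poo07} predicted that $\gon(X_G) \geq c\,[S:G]$ for some $c>0$ depending on neither $p$ nor $G$. The purpose of this note is to prove this.

\begin{theorem} \label{IntroTheorem1}
For every prime $p$ and every open subgroup $G \subseteq S$ containing $-1$, the curve $X_G$ over $\ovl{\bb{F}}_p$ satisfies
$$\gon(X_G) > \frac{[S:G]}{96}.$$
\end{theorem}

For levels prime to $p$ our constant is slightly better. Set $c_2 = 60$ and
$$c_p = 96 - \frac{144}{p+1} \ \text{ if } p \equiv 3 \bmod 4, \qquad c_p = 96 - \frac{144}{p+3} \ \text{ if } p \equiv 1 \bmod 4,$$
so that $c_3 = 60$ and $c_5 = c_7 = 78$. Reducing modulo a prime of good reduction then gives the following.

\begin{theorem} \label{IntroTheorem2}
Let $\Gamma \subseteq \PSL_2(\bb{Z})$ be a congruence subgroup of index $D$, and let $p$ be any prime not dividing its level. Then the complex curve $X_\Gamma$ satisfies $\gon(X_\Gamma) \geq D/c_p$. In particular, $\gon(X_\Gamma) > D/96$ for every congruence subgroup.
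\end{theorem}

Thus the gonality bound predicted by Selberg's conjecture holds unconditionally. Equivalently, the reduction factor of a modular function, in the sense of Br\"oker and Stevenhagen \cite{BS08}, is always less than $96$. Theorem \ref{IntroTheorem1} also makes Poonen's uniform open image theorem linear in the gonality and independent of the characteristic.

\begin{theorem} \label{IntroTheorem3}
Let $B$ be a curve of gonality $d$ over an algebraically closed field of characteristic $p>0$, and let $E$ be an elliptic curve over its function field with non-constant $j$-invariant. Then the image of the Galois action on the Tate modules of $E$ has index less than $192d$ in $S$.
\end{theorem}

The main theorem of \cite{Poo07} is that $\gon(X_G) \to \infty$ when $p$ is fixed. For level prime to $p$ and index $D$, the bound obtained there is $\big((p-1)D/(12(p^2+1))\big)^{1/2}$. It comes from Ogg's count of supersingular points \cite{Ogg74}, in the form given in \cite{BGGP05}, together with a comparison of the gonalities over $\bb{F}_{p^2}$ and $\ovl{\bb{F}}_p$. For level a power of $p$, a linear bound follows from the work of Schweizer \cite{Sch05}.
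\par
The number $96$ cannot be replaced by anything smaller than $72$. Indeed, Weber's function $\mathfrak{f}$ has level $48$ and satisfies $j = (\mathfrak{f}^{24}-16)^3/\mathfrak{f}^{24}$, so it defines a modular curve of genus $0$ and index $72$. The values $c_2 = c_3 = 60$ are optimal, as $X(5)$ shows. We do not know the best constant for all levels. Nor do we have a conceptual explanation for why $c_p$ tends exactly to the value given by Selberg's conjecture. Our argument says nothing about the Laplacian.
\par
Like Ogg, we use that the supersingular points are rational over $\bb{F}_{p^2}$. We count them with high multiplicity, by the method of Stepanov \cite{Ste69} in the geometric form due to St\"ohr and Voloch \cite{SV86}. An auxiliary function satisfying a differential equation appears in Stepanov's method already in the work of Heath-Brown \cite{HB96}. The new step here is to apply the St\"ohr--Voloch construction to the tensor product of a pencil with a symmetric power of the Gauss--Manin connection, whose $p$-curvature rules out any degeneracy. This yields the following family of inequalities.

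\begin{proposition} \label{IntroInequality}
Let $N \geq 3$ be prime to $p$ and let $D = |\SL_2(\bb{Z}/N\bb{Z})|/2$. For every integer $J$ with $0 \leq 2J < p$, the curve $X(N)$ over $\ovl{\bb{F}}_p$ satisfies
$$\gon(X(N)) \geq \frac{(J+1)(p-2J-1)}{p^2+2J+1} \cdot \frac{D}{12}.$$
\end{proposition}

Let us sketch the argument, starting with $J = 0$. Put $q = p^2$ and $\kappa = D/12$. Let $f$ be a function of degree $\gamma$ on $X(N)$, and let $g$ be obtained by applying the $q$-power Frobenius to the coefficients of $f$. Then $g$ and $f^q$ agree at all $(p-1)\kappa$ supersingular points, so $(q+1)\gamma \geq (p-1)\kappa$. This is a function field version of the congruence used by Amoroso and Dvornicich \cite{AD00}, and it loses a factor of about $p$.
\par
The supersingular points are also the points where two lines in the de Rham cohomology $\cH$ agree, namely the Hodge line and the conjugate line. The conjugate line is horizontal, just as $f^q$ has derivative zero. So we have two sections of $\bb{P}^1 \times \bb{P}(\cH)$ which meet at every supersingular point: a moving one, given by $g$ and the Hodge line, and a horizontal one, given by $f^q$ and the conjugate line. We take the form of bidegree $(1,J)$ that osculates the first section and evaluate it on the second. The result vanishes to order $2J+1$ at each supersingular point. Replacing $J$ by $J+1$ adds $2(p-1)\kappa$ zeros but only about $(p+4J)\kappa$ to the degree, while the expensive function $f^q$ still occurs just once. We therefore gain until $J$ is close to $p/4$, at which point $p^2\gamma$ must be at least about $p^2\kappa/8$.
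\par
\quad
\par
\textbf{AI Disclosure:} The proofs and the text of this note were produced by the AI model Claude.

\section{Gonality of Modular Curves}
We begin by fixing notation. Let $k = \ovl{\bb{F}}_p$, let $q = p^2$, and let $N \geq 3$ be prime to $p$. Let $X = X(N)$ be the smooth projective connected curve over $k$ that compactifies the moduli of elliptic curves with full level $N$ structure of fixed Weil pairing. We write $K$ for its function field, $C$ for its reduced divisor of cusps, and $\kappa = D/12$ with $D$ as in Proposition \ref{IntroInequality}. Let $\cH$ be the first de Rham cohomology of the universal elliptic curve, with its canonical extension over $C$, and let $\omega \subseteq \cH$ be the Hodge line bundle.
\par
We need three standard facts. For the first two, see \cite[Section 2.0 and Appendix 1]{Kat73}, \cite{Kat77} and \cite[Sections 10.13 and 12.4]{KM85}. For the third, see \cite[Section 3]{Poo07}.

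\begin{enumerate}[(a)]
\item There is an exact sequence $0 \to \omega \to \cH \xrightarrow{u} \omega^{-1} \to 0$, and we have $\deg \omega = \kappa$ and $\deg \Omega^1_X(C) = 2\kappa$. The Gauss--Manin connection $\nabla: \cH \to \cH \otimes \Omega^1_X(C)$ induces the trivial connection on $\det \cH = \cO_X$. Its residue at each cusp is nilpotent and non-zero.
\item Pullback by the Verschiebung gives a surjection $v: \cH \to \omega^{p}$. It is horizontal for the connection on $\omega^p$ that kills $p$-th powers of local sections of $\omega$. Its restriction to $\omega$ is the Hasse invariant, which has a simple zero at each supersingular point and no other zeros. In particular there are $(p-1)\kappa$ supersingular points.
\item The curve $X$ has a model over $\bb{F}_q$ on which every supersingular point is rational.
\end{enumerate}

Statement (b) holds at the cusps too. On the Tate curve, $\cH$ has a basis consisting of the canonical differential $\omega_{\mathrm{can}}$ and its derivative along a logarithmic vector field, and $v$ sends these to $\omega_{\mathrm{can}}^p$ and $0$.
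\par
We turn to the proof of Proposition \ref{IntroInequality}. Let $f \in K$ be a non-constant function of minimal degree $\gamma$. By minimality $f$ is not a $p$-th power. The model in (c) lets the $q$-power Frobenius of $k$ act on $K$ through the coefficients, and we let $g$ be the image of $f$ under this automorphism. Then $g$ has degree $\gamma$ and is not a $p$-th power, so $dg \neq 0$. At every $\bb{F}_q$-rational point $x$ we have
\begin{equation} \label{Frobenius}
g(x) = f(x)^q \quad \text{in } \bb{P}^1(k).
\end{equation}
The maps $g, f^q: X \to \bb{P}^1$ correspond to surjections
$$\alpha: \cO_X^2 \to L, \qquad \beta: \cO_X^2 \to L'$$
onto line bundles of degrees $\gamma$ and $q\gamma$. Away from the poles of $g$ and $f$, they are given by $(a,b) \mapsto a+bg$ and $(a,b) \mapsto a+bf^q$. Near a pole one divides these formulas by $g$ and $f^q$ respectively.
\par
Fix $J$ with $0 \leq 2J < p$, and define
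$$\cE = \cO_X^2 \otimes \Sym^J \cH.$$
This is a vector bundle of rank $n = 2J+2$ and degree $0$. We give it the connection induced by the trivial connection on $\cO_X^2$ and the Gauss--Manin connection, and we write $\nabla$ for this connection and for its dual. There are two surjections
$$\pi = \alpha \otimes u^J: \cE \to M = L \otimes \omega^{-J}, \qquad h = \beta \otimes v^J: \cE \to M' = L' \otimes \omega^{pJ},$$
where
\begin{equation} \label{Degrees}
\deg M = \gamma - J\kappa, \qquad \deg M' = q\gamma + pJ\kappa.
\end{equation}
After choosing local generators of $M$ and $M'$, we may regard $\pi$ and $h$ as local sections of $\cE^{\vee}$. They have the following properties.

\begin{enumerate}[(i)]
\item Near any point, the generator of $M'$ can be chosen so that $\nabla h = 0$. This holds because the entries of $\beta$ are $q$-th powers and $v$ is horizontal.
\item At a supersingular point $x$, the non-zero linear forms $\pi(x)$ and $h(x)$ are proportional. Indeed $\alpha(x)$ and $\beta(x)$ have the same kernel by (c) and \eqref{Frobenius}, while $u(x)$ and $v(x)$ both have the fiber of $\omega$ as their kernel by (b).
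\end{enumerate}

Next we introduce the osculating flag of $\pi$. Choose a non-zero $k$-derivation $\delta$ of $K$ and a generator of the generic fiber $M_K$. Set $W_0 = 0$ and
$$W_i = \operatorname{span}_K(\pi, \nabla_\delta \pi, \ldots, \nabla_\delta^{i-1} \pi) \subseteq \cE_K^{\vee}.$$
For $a,b \in K^{\times}$, the Leibniz rule gives
\begin{equation} \label{Rescale}
\nabla_{b\delta}^{\,i}(a\pi) \equiv a b^i\, \nabla_\delta^i \pi \pmod{W_i},
\end{equation}
so the spaces $W_i$ do not depend on these choices. In positive characteristic a flag of this kind may stop early. We show that ours does not.

\begin{proposition} \label{Flag1}
We have $\dim_K W_i = i$ for $0 \leq i \leq n$. Moreover $h \notin W_{n-1}$.
\end{proposition}

\begin{proof}
Let $z \in K$ be a uniformizer at a cusp and take $\delta = d/dz$. As $\delta^p = 0$, the $p$-curvature $\psi = \nabla_\delta^p$ is $K$-linear, and it commutes with $\nabla_\delta$.
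\par
We first determine $\psi$ on $\cH_K$. It acts as zero on the quotient $\cH_K/\ker v$ by (b), and it has trace zero by (a). Hence it also acts as zero on $\ker v$. On the other hand,
$$z^p \psi = \prod_{i=0}^{p-1} (z\nabla_\delta - i) = (z\nabla_\delta)^p - z\nabla_\delta.$$
The value of this operator at the cusp is $R^p - R = -R \neq 0$, where $R$ is the residue. So $\psi \neq 0$, and $\cH_K$ has a basis $\eta, \nu$ with $\psi\eta = \nu$, $\psi\nu = 0$ and $\ker v = K\nu$. Since the Hasse invariant is not identically zero, we have $u(\nu) \neq 0$.
\par
The $p$-th power of a derivation is a derivation, so on $\Sym^J \cH_K$ we have $\psi(\eta^i\nu^{J-i}) = i\,\eta^{i-1}\nu^{J-i+1}$. As $J < p$, it follows that $\psi$ is nilpotent on $\cE_K$ with kernel $K^2 \otimes \nu^J$.
\par
Now suppose that $W_{i+1} = W_i$ for some $i < n$. Then $W_i$ is a proper $\nabla$-stable subspace containing $\pi$. Its annihilator $F \subseteq \cE_K$ is non-zero, $\nabla$-stable and contained in $\ker \pi$. The nilpotent operator $\psi$ preserves $F$, so $F \cap \ker \psi$ is again non-zero and $\nabla$-stable. Since $u(\nu) \neq 0$, the space $\ker \pi \cap \ker \psi$ is the line spanned by $w = (g,-1) \otimes \nu^J$. This line must therefore be $\nabla$-stable. But $K\nu$ is $\nabla$-stable, and so
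$$\nabla_\delta w \equiv (\delta g, 0) \otimes \nu^J \pmod{Kw}.$$
The right hand side is not in $Kw$ because $\delta g \neq 0$. This contradiction proves the first claim.
\par
For the second claim, normalize $h$ as in (i). If $h \in W_i \setminus W_{i-1}$ for some $1 \leq i \leq n-1$, then the first claim shows that $\nabla_\delta h \in W_{i+1} \setminus W_i$. This is impossible as $\nabla_\delta h = 0$.
\end{proof}

Let $\cE^i \subseteq \cE$ be the subbundle whose generic fiber is the annihilator of $W_i$. By Proposition \ref{Flag1}, it has rank $n-i$. In particular $\Lambda = \cE^{n-1}$ is a line bundle, and the restriction
$$h|_\Lambda: \Lambda \to M'$$
is non-zero. This is our auxiliary section. We bound first its degree and then its order of vanishing.

\begin{proposition} \label{Flag2}
We have $\deg \Lambda \geq -(2J+1)(\gamma + J\kappa)$.
\end{proposition}

\begin{proof}
Near any point of $X$, choose a local generator of $M$ and a local generator $\delta$ of the dual of $\Omega^1_X(C)$. Since $\nabla$ has logarithmic poles, $\nabla_\delta^i \pi$ is a regular section of $\cE^{\vee}$. By \eqref{Rescale}, the restrictions of these sections to $\cE^i$ glue to a map of line bundles
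$$\cE^i/\cE^{i+1} \to M \otimes \Omega^1_X(C)^{\otimes i}.$$
For $i < n$ this map is non-zero by Proposition \ref{Flag1}, so $\deg(\cE^i/\cE^{i+1}) \leq \gamma - J\kappa + 2i\kappa$. We sum over $0 \leq i \leq 2J$ and use $\deg \cE = 0$ to get
$$-\deg \Lambda \leq (2J+1)(\gamma - J\kappa) + 2J(2J+1)\kappa = (2J+1)(\gamma + J\kappa). \qedhere$$
\end{proof}

\begin{proposition} \label{Flag3}
The map $h|_\Lambda$ vanishes to order at least $2J+1$ at every supersingular point.
\end{proposition}

\begin{proof}
Let $x$ be a supersingular point, let $z$ be a uniformizer at $x$, and take $\delta = d/dz$. The connection is regular at $x$. By (i) and (ii), we may choose the local generators so that $\nabla h = 0$ and $h(x) = \pi(x)$. As $2J < p$, we can form the truncated Taylor series
$$h_0 = \sum_{i=0}^{2J} \frac{(-z)^i}{i!}\, \nabla_\delta^i \pi.$$
It lies in $W_{n-1}$, so it kills $\Lambda$. It is thus enough to show that $r = h - h_0$ is divisible by $z^{2J+1}$. We have $r(x) = 0$, and differentiating $h_0$ gives a telescoping sum, so that
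$$\nabla_\delta r = -\frac{z^{2J}}{(2J)!}\, \nabla_\delta^{2J+1}\pi.$$
Suppose that $r$ vanishes to order exactly $m$, where $1 \leq m \leq 2J$. Then $p \nmid m$, so $\nabla_\delta r$ vanishes to order exactly $m-1 < 2J$. This contradicts the last formula.
\end{proof}

The non-zero map $h|_\Lambda$ has $\deg M' - \deg \Lambda$ zeros, counted with multiplicity. Combining (b) and \eqref{Degrees} with Propositions \ref{Flag2} and \ref{Flag3}, we obtain
$$(2J+1)(p-1)\kappa \leq q\gamma + pJ\kappa + (2J+1)(\gamma + J\kappa).$$
This rearranges to $(J+1)(p-2J-1)\kappa \leq (p^2+2J+1)\gamma$, which is Proposition \ref{IntroInequality}.
\par
It remains to choose $J$. For $p = 2$ we take $J = 0$ and get $\gamma \geq D/60$. For $p \equiv 3 \bmod 4$ we take $J = (p-3)/4$, and for $p \equiv 1 \bmod 4$ we take $J = (p-5)/4$. The quantity $12(p^2+2J+1)/\big((J+1)(p-2J-1)\big)$ then equals
$$\frac{48(2p-1)}{p+1} \quad \text{and} \quad \frac{48(2p+3)}{p+3}$$
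respectively, which is $c_p$ in both cases. Hence for every $p$ and every $N \geq 3$ prime to $p$, we have
\begin{equation} \label{PrimeToP}
\gon(X(N)_k) \geq D/c_p > D/96.
\end{equation}

\begin{proof}[Proof of Theorem \ref{IntroTheorem2}]
Let $N \geq 3$ be a multiple of the level of $\Gamma$ that is prime to $p$. If $X(N) \to X_\Gamma$ has degree $m$, then $\gon(X(N)) \leq m \gon(X_\Gamma)$, while the index is multiplied by $m$. So it is enough to treat $X(N)$.
\par
Its gonality $\gamma$ over $\bb{C}$ equals its gonality over $\ovl{\bb{Q}}$. Thus over some number field it carries a line bundle of degree $\gamma$ with two independent sections. The curve $X(N)$ has a smooth projective model at a place above $p$, and the line bundle extends to this model. By semicontinuity, its reduction has two independent sections as well. Their ratio is a non-constant function of degree at most $\gamma$ on $X(N)_k$, and we conclude by \eqref{PrimeToP}.
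\end{proof}

We now add level structure at $p$. For $e \geq 0$, let $Z_e \to X$ be the Igusa curve of level $p^e$, so that $Z_0 = X$. By \cite[Section 12.6]{KM85}, it is a smooth projective connected curve. Away from the cusps, and in particular above the supersingular points, it represents the choice of a Drinfeld generator $P$ of the kernel of the iterated Verschiebung $E^{(p^e)} \to E$. The cover $Z_e \to X$ is Galois with group $(\bb{Z}/p^e\bb{Z})^{\times}$, which acts by multiplication on $P$. For $e \geq 1$, the quotient of $Z_e$ by
$$T_e = \ker\big((\bb{Z}/p^e\bb{Z})^{\times} \to (\bb{Z}/p^{e-1}\bb{Z})^{\times}\big)$$
is $Z_{e-1}$. The following is an argument of Castelnuovo--Severi type; compare \cite{Sch05}. We write $\varphi$ for Euler's function.

\begin{proposition} \label{Igusa1}
For all $e \geq 0$, we have $\gon(Z_e) > \varphi(p^e)D/96$.
\end{proposition}

\begin{proof}
The case $e = 0$ is \eqref{PrimeToP}, and we induct on $e$. Let $f$ be a non-constant function on $Z_e$. If $f$ is invariant under $T_e$, then it comes from $Z_{e-1}$. In that case $\deg f \geq |T_e| \gon(Z_{e-1})$, which suffices.
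\par
Otherwise $f \circ \tau \neq f$ for some $\tau \in T_e$. The pullback of the diagonal under $(f, f \circ \tau): Z_e \to \bb{P}^1 \times \bb{P}^1$ is then an effective divisor of degree $2\deg f$. Let $y \in Z_e$ lie above a supersingular point, and let $\mathfrak{m}$ be the maximal ideal of its completed local ring. The universal point $P$ reduces to the origin at $y$, so it lies in the formal group of $E^{(p^e)}$ and has coordinate $t \in \mathfrak{m}$. In characteristic $p$, multiplication by $p^{e-1}$ on a formal group is a power series in $t^{p^{e-1}}$. Since $\tau \equiv 1 \bmod p^{e-1}$, we get $\tau P \equiv P$ modulo $\mathfrak{m}^{p^{e-1}}$. By the moduli interpretation, $\tau$ fixes $y$ and acts trivially on the local ring modulo $\mathfrak{m}^{p^{e-1}}$. One of $f$ and $1/f$ is regular at $y$, so our divisor has multiplicity at least $p^{e-1}$ there. Summing over the supersingular points gives
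$$2 \deg f \geq p^{e-1}(p-1)\kappa = \varphi(p^e)D/12,$$
which is more than we need.
\end{proof}

\begin{proof}[Proof of Theorem \ref{IntroTheorem1}]
Choose $e \geq 0$ and $N \geq 3$ prime to $p$ such that $G$ is the preimage of a subgroup $\ovl{G}$ of $(\bb{Z}/p^e\bb{Z})^{\times} \times \SL_2(\bb{Z}/N\bb{Z})$. This product has order $2\varphi(p^e)D$ and acts on $Z_e$ with kernel $\{\pm 1\}$. By definition $X_G = Z_e/\ovl{G}$, so the map $Z_e \to X_G$ has degree $|\ovl{G}|/2$. Proposition \ref{Igusa1} now gives
$$\gon(X_G) \geq \frac{2\gon(Z_e)}{|\ovl{G}|} > \frac{2\varphi(p^e)D}{96\,|\ovl{G}|} = \frac{[S:G]}{96}. \qedhere$$
\end{proof}

Finally we deduce Theorem \ref{IntroTheorem3}, following the argument of \cite{Poo07}. Let $H \subseteq S$ be the image of Galois, and let $G$ be any open subgroup containing $H$ and $-1$. The elliptic curve $E$ defines a map $B \to X_G$, which is non-constant because $j(E)$ is. Gonality is unchanged by an extension of algebraically closed fields, and it does not increase on passing to the target of a non-constant map \cite[Proposition A.1]{Poo07}. So $\gon(X_G) \leq d$, and $[S:G] < 96d$ by Theorem \ref{IntroTheorem1}. The closed subgroup $\pm H$ is the intersection of all such $G$. Hence $[S:\pm H] < 96d$, and $[S:H] < 192d$ as claimed.

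\begin{thebibliography}{BGGP05}

\bibitem[Abr96]{Abr96} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices (1996), no. 20, 1005--1011.

\bibitem[AD00]{AD00} F. Amoroso and R. Dvornicich, \emph{A lower bound for the height in abelian extensions}, J. Number Theory \textbf{80} (2000), 260--272.

\bibitem[BGGP05]{BGGP05} M. Baker, E. Gonz\'alez-Jim\'enez, J. Gonz\'alez and B. Poonen, \emph{Finiteness results for modular curves of genus at least 2}, Amer. J. Math. \textbf{127} (2005), 1325--1387.

\bibitem[BS08]{BS08} R. Br\"oker and P. Stevenhagen, \emph{Constructing elliptic curves of prime order}, in Computational arithmetic geometry, Contemp. Math. \textbf{463}, Amer. Math. Soc., 2008, 17--28.

\bibitem[HB96]{HB96} D. R. Heath-Brown, \emph{An estimate for Heilbronn's exponential sum}, in Analytic number theory, Vol. 2, Progr. Math. \textbf{139}, Birkh\"auser, 1996, 451--463.

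\bibitem[Kat73]{Kat73} N. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, in Modular functions of one variable III, Lecture Notes in Math. \textbf{350}, Springer, 1973, 69--190.

\bibitem[Kat77]{Kat77} N. Katz, \emph{A result on modular forms in characteristic $p$}, in Modular functions of one variable V, Lecture Notes in Math. \textbf{601}, Springer, 1977, 53--61.

\bibitem[KM85]{KM85} N. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Stud. \textbf{108}, Princeton Univ. Press, 1985.

\bibitem[KS03]{KS03} H. Kim and P. Sarnak, \emph{Refined estimates towards the Ramanujan and Selberg conjectures}, Appendix 2 to H. Kim, J. Amer. Math. Soc. \textbf{16} (2003), 139--183.

\bibitem[LY82]{LY82} P. Li and S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. \textbf{69} (1982), 269--291.

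\bibitem[Ogg74]{Ogg74} A. Ogg, \emph{Hyperelliptic modular curves}, Bull. Soc. Math. France \textbf{102} (1974), 449--462.

\bibitem[Poo07]{Poo07} B. Poonen, \emph{Gonality of modular curves in characteristic $p$}, Math. Res. Lett. \textbf{14} (2007), 691--701.

\bibitem[Sch05]{Sch05} A. Schweizer, \emph{On the $p^e$-torsion of elliptic curves and elliptic surfaces in characteristic $p$}, Trans. Amer. Math. Soc. \textbf{357} (2005), 1047--1059.

\bibitem[Ste69]{Ste69} S. A. Stepanov, \emph{On the number of points of a hyperelliptic curve over a finite prime field}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{33} (1969), 1171--1181.

\bibitem[SV86]{SV86} K.-O. St\"ohr and J. F. Voloch, \emph{Weierstrass points and curves over finite fields}, Proc. London Math. Soc. (3) \textbf{52} (1986), 1--19.

\end{thebibliography}
\end{document}
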